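\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lema}{Lemma}[section]
\newtheorem{Rm}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\one}{\mathbf 1}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}

\title[Riesz transforms with measurable coefficients]{Principal values and variation operators for Riesz transforms in the Schr\"odinger setting with measurable coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\cL=-\dv A\nabla+V$, where $A$ is any bounded measurable complex elliptic matrix and $V$ is zero or a reverse H\"older potential. We prove that $\nabla\cL^{-1/2}$ is a principal value singular integral: its sharp truncations converge almost everywhere and satisfy variation and jump inequalities in $L^2$. For real $A$ the variation operator is also bounded in $L^p$, $1<p\le2$, and of weak type $(1,1)$. For $V=0$ this is a pointwise form of the Kato square root theorem. The proof shows that every such matrix $A$ homogenizes at most points and scales, with errors that form a Carleson measure.
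\end{abstract}

\section{Introduction and main results}

Let $n\ge2$. We study the operators
$$
L=-\dv A\nabla,\qquad \cL=L+V,
$$
defined in $L^2(\R^n)$ by their sesquilinear forms. The matrix $A$ has complex measurable entries, and we only assume that
$$
\operatorname{Re}A(x)\xi\cdot\bar\xi\ge\lambda|\xi|^2,\qquad |A(x)|\le\Lambda,\qquad x\in\R^n,\ \xi\in\mathbb C^n,
$$
with $\lambda>0$. Either $V\equiv0$, or $n\ge3$ and $V$ is a nonzero nonnegative function in the reverse H\"older class $B_{n/2}$, which means that
$$
\Big(\frac1{|B|}\int_BV^{n/2}\Big)^{2/n}\le\frac C{|B|}\int_BV\qquad\text{for all balls }B.
$$
The associated Riesz transforms are $R=\nabla L^{-1/2}$ and $R^{\cL}=\nabla\cL^{-1/2}$.

For $A=I$ these operators are well understood pointwise. Campbell, Jones, Reinhold and Wierdl \cite{CJRW1,CJRW2} obtained variation inequalities for the truncations of the classical Riesz transforms. Shen \cite{Sh} found the $L^p$ bounds for $R^{\cL}$. Betancor, Fari\~na, Harboure and Rodr\'iguez-Mesa \cite{BFHR} proved that $R^{\cL}$ is a principal value integral and bounded the variation of its truncations. Their method is to compare the kernel of $R^{\cL}$ with the classical odd kernel near the diagonal.

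For measurable $A$, the $L^2$-boundedness of $R$ is already the solution of the Kato square root problem, due to Auscher, Hofmann, Lacey, McIntosh and Tchamitchian \cite{AHLMT}. Its $L^p$ theory is presented in \cite{Aus}, and potentials were added in \cite{Bai,MT}. Weak type $(1,1)$ bounds for Riesz transforms have recently been obtained in great generality \cite{OSS,CJLL,Ou}. These are results about the operator, not about its truncations. For the truncations there are two obstacles. Gradients of solutions are not locally bounded, so the kernel has no Calder\'on--Zygmund size estimate and Cotlar's inequality is not available. Also, the kernel has no visible cancellation on spheres, and there is no fixed convolution kernel with which to compare it. We overcome both obstacles without any further assumption on $A$.

If $w$ is a vector valued function on a subset of $(0,\infty)$ and $\rho\ge1$, its variation is
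$$
V_\rho(w)=\sup_{t_0<\dots<t_N}\Big(\sum_{j=1}^N|w(t_j)-w(t_{j-1})|^\rho\Big)^{1/\rho}.
$$
For $\alpha>0$, the jump function $N_\alpha(w)$ is the supremum of those $N$ for which there are $s_1<t_1\le s_2<t_2\le\dots\le s_N<t_N$ with $|w(t_j)-w(s_j)|>\alpha$. Both are applied pointwise in $x$ to families of functions.

Our first result concerns the semigroups generated by $L$. We use the version of $\nabla T_tg(x)$ that is continuous in $t>0$.

\begin{Th}\label{Tsemi}
Let $\rho>2$, and let $T_t=e^{-tL}$ or $T_t=e^{-t\sqrt L}$. For every $g\in W^{1,2}(\R^n)$,
$$
\|V_\rho(\nabla T_tg)\|_2\le C\|\nabla g\|_2,
$$
and $\nabla T_tg(x)\to\nabla g(x)$, as $t\to0^+$, for almost every $x$.
\end{Th}

The maximal estimates and convergence theorems known to us for such gradients involve averages over Whitney regions \cite{KP,AS}. The variation theorems for positive or sub-Markovian semigroups \cite{LX,LMWW} do not cover $\nabla T_t$.

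Next we represent the Riesz transform as a singular integral.

\begin{Prop}\label{Ppv}
The operator $R^{\cL}$ extends boundedly to $L^2(\R^n)$, and there is a measurable kernel $R^{\cL}(x,y)$ with the following property. If $f\in L^2(\R^n)$, then for almost every $x$ the integrals
$$
R^{\cL,\varepsilon}f(x)=\int_{|x-y|>\varepsilon}R^{\cL}(x,y)f(y)\,dy,\qquad\varepsilon>0,
$$
converge absolutely, and $R^{\cL}f(x)=\lim_{\varepsilon\to0^+}R^{\cL,\varepsilon}f(x)$.
\end{Prop}

This property determines the kernel almost everywhere. The main result of the paper is the following.

\begin{Th}\label{Tmain}
Let $\rho>2$. For every $f\in L^2(\R^n)$,
$$
\|V_\rho(R^{\cL,\varepsilon}f)\|_2+\sup_{\alpha>0}\alpha\|N_\alpha(R^{\cL,\varepsilon}f)^{1/2}\|_2\le C\|f\|_2 .
$$
In particular, the maximal operator $\sup_{\varepsilon>0}|R^{\cL,\varepsilon}f|$ is bounded in $L^2(\R^n)$.
\end{Th}

For real coefficients we reach the endpoint $p=1$.

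\begin{Th}\label{Treal}
Suppose that $A$ is real, not necessarily symmetric, and let $\rho>2$. Then $f\mapsto V_\rho(R^{\cL,\varepsilon}f)$ is bounded in $L^p(\R^n)$ for $1<p\le2$, and from $L^1(\R^n)$ into $L^{1,\infty}(\R^n)$. The principal value exists almost everywhere for all $f\in L^p(\R^n)$, $1\le p\le2$.
\end{Th}

To our knowledge, the principal value representation and the maximal inequality are new even when $V=0$ and $A$ is real and symmetric.

The missing cancellation comes from Theorem \ref{Thom}. At each point and scale, the kernel is a matrix independent of $y$ times an odd constant coefficient kernel, up to an error whose square is a Carleson measure. Expansions of this type were found by Avellaneda and Lin \cite{AL} for periodic coefficients. We use the two-scale identity of homogenization theory, with a skew-symmetric flux potential as in \cite{GNO}. In our setting the Kato theorem, applied to an auxiliary system, takes the place of periodicity.

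The missing size estimate is replaced by Meyers' inequality and a change of time by the square function. This follows the model of martingale theory \cite{Lep} and is related to the Christ--Kiselev lemma \cite{CK}. The separation of long and short variations and the treatment of cubes meeting a sphere come from \cite{CJRW2,JSW}. The comparison at the critical radius of $V$ comes from \cite{Sh,BFHR}.

Section 2 explains the procedure and contains the approximation of the kernel. Theorem \ref{Tsemi} is proved in Section 3, Proposition \ref{Ppv} and Theorem \ref{Tmain} in Section 4, and Theorem \ref{Treal} in Section 5.

The positive constants $c$ and $C$ may vary from line to line. They depend only on $n,\lambda,\Lambda$, the exponents involved and the reverse H\"older constant of $V$. We write $\D=2^{\mathbb Z}$, $\ell(Q)$ and $x_Q$ for the side and center of a cube $Q$, and $Q_0$ for the unit cube centered at $0$. Also $[h]_{p,Q}=(|Q|^{-1}\int_Q|h|^p)^{1/p}$ and $\mathcal M_ph(x)=\sup_{Q\ni x}[h]_{p,Q}$.

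\section{Procedure and auxiliary results}

Put $m=2n+2$, $c_m^{-1}=\int_0^\infty(1+u^2)^{-m}du$, and
$$
J_t=(1+t^2L)^{-1},\quad \cJ_t=(1+t^2\cL)^{-1},\quad K_t=t\nabla J_t^m,\quad \cK_t=t\nabla\cJ_t^m .
$$
Since $z^{-1/2}=c_m\int_0^\infty(1+t^2z)^{-m}dt$, we shall take
\begin{equation}\label{kernel}
R^{\cL}(x,y)=c_m\int_0^\infty\cK_t(x,y)\frac{dt}t .
\end{equation}
The procedure has three steps. We first bound the variation of the truncations in the parameter $t$,
$$
S_rf=c_m\int_r^\infty K_tf\,\frac{dt}t,\qquad r\in\D .
$$
We then compare the sharp truncations with these, which is where Theorem \ref{Thom} is needed. Finally we compare $\cK_t$ with $K_t$.

Our hypotheses are invariant under translations and dilations. We shall often take $t=1$, place a given point at the origin, and drop the subscript $t$.

We use two known results. The first is the Kato theorem for systems \cite{AHLMT,AHMT}. If $\mathbf L=-\dv\mathbf A\nabla$ is a system with bounded measurable, pointwise elliptic coefficients, then the domain of $\mathbf L^{1/2}$ is $W^{1,2}$ and
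\begin{equation}\label{kato}
\int_0^\infty\|(1+t^2\mathbf L)^{-1}g-g\|_2^2\frac{dt}{t^3}\sim\|\mathbf L^{1/2}g\|_2^2\sim\|\nabla g\|_2^2 .
\end{equation}

The second is the $L^p$ theory near $p=2$ \cite{Mey,Aus}. There is $q_0>2$ such that, for $q_0'\le p\le q_0$, the map $1+L:W^{1,p}\to W^{-1,p}$ is an isomorphism, $R$ is bounded in $L^p$, and $L$ has a bounded holomorphic functional calculus in $L^p$ on a sector $\Sigma$ of half-angle less than $\pi/2$. The same holds for $L^*$. We define $s$ by $1/s=1/2-1/q_0$, and decrease $q_0$ so that $s>n$.

Let $\Psi$ be the class of holomorphic functions on $\Sigma$ that are $O(\min\{|z|,|z|^{-1}\}^\epsilon)$ for some $\epsilon>0$. The functional calculus, Khintchine's inequality and duality give, for $\psi\in\Psi$ and $q_0'\le p\le q_0$,
\begin{gather}
\sum_{t\in\D}\|\psi(t^2L)f\|_2^2+\int_0^\infty\|\psi(t^2L)f\|_2^2\frac{dt}t\le C\|f\|_2^2,\label{sq}\\
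\Big\|\sum_{t\in\D}\psi(t^2L)h_t\Big\|_p\le C\Big\|\Big(\sum_{t\in\D}|h_t|^2\Big)^{1/2}\Big\|_p.\label{syn}
\end{gather}

Let $\|u\|_{p,\beta}=\|e^{-\beta|x|}u\|_p$ be the norm of $L^p_\beta$, and let $W^{k,p}_\beta=e^{\beta\sqrt{1+|x|^2}}W^{k,p}$. Conjugation by this weight changes $1+L$ by an operator of norm $O(|\beta|)$ from $W^{1,p}$ to $W^{-1,p}$. Hence there is $\kappa_0\in(0,1)$ such that, for $|\beta|\le\kappa_0$, the following maps are bounded:
\begin{equation}\label{weight}
J:W^{-1,p}_\beta\to W^{1,p}_\beta\quad(q_0'\le p\le q_0),\qquad
J:L^2_\beta\to W^{1,q_0}_\beta,\qquad J:W^{-1,q_0'}_\beta\to L^2_\beta .
\end{equation}
The last two follow from the first by the Sobolev embedding. By the Lax--Milgram lemma, the first also holds with $p=2$ for $\cJ$ and for elliptic systems, and $V^{1/2}\cJ$ is bounded from $L^2_\beta$ to $L^2_\beta$.

In what follows $\kappa\in(0,\kappa_0/10)$ is fixed, small enough in terms of $n,\lambda,\Lambda$. We put
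$$
\langle f\rangle_t(x)=\Big(t^{-n}\int|f(y)|^2e^{-\kappa|x-y|/t}dy\Big)^{1/2}.
$$

\begin{Lema}\label{Lker}
(i) If $-\kappa_0\le\beta<\beta'\le\kappa_0$, then $J$ and $\cJ$ belong to the Schatten class $\mathcal S_{2n}$ as maps from $L^2_\beta$ to $L^2_{\beta'}$. Thus a product containing $n$ such factors, and otherwise bounded factors, is Hilbert--Schmidt.

(ii) If $j\ge n+1$, then $\nabla J^j$ has a kernel $k_j(x,y)$, and $x\mapsto\|k_j(x,\cdot)\|_{2,-3\kappa}$ has norm at most $C$ in $L^{q_0}(Q_0)$. If $j\ge n+2$, the same is true of $\nabla_yk_j$.
\end{Lema}

\begin{proof}
The inclusion $W^{1,2}_\beta\subset L^2_{\beta'}$ is equivalent to the operator $e^{-(\beta'-\beta)|x|}(1-\Delta)^{-1/2}$ on $L^2$. This is in $\mathcal S_{2n}$, because $g(x)h(-i\nabla)\in\mathcal S_p$ whenever $g,h\in L^p$ and $2\le p<\infty$ \cite[Theorem 4.1]{Si}. This proves (i).

Let $\{h_i\}$ be an orthonormal basis of $L^2_{3\kappa}$. By (i) and \eqref{weight}, $\sum_i\|\nabla J^jh_i\|^2_{L^{q_0}(Q_0)}\le C$. So the kernel exists, and $\|k_j(x,\cdot)\|^2_{2,-3\kappa}=\sum_i|\nabla J^jh_i(x)|^2$. Minkowski's inequality gives the bound. For $\nabla_yk_j$ we apply the same argument to $\nabla J^{j-1}(J\dv)$.
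\end{proof}

It follows that the function
$$
G_t(x)=\Big(t^n\int\big(|K_t(x,y)|^2+t^2|\nabla_yK_t(x,y)|^2\big)e^{2\kappa|x-y|/t}dy\Big)^{1/2}
$$
satisfies $[G_t]_{q_0,Q}\le C$ when $\ell(Q)\sim t$. Since $\langle f\rangle_t$ is essentially constant on such cubes,
\begin{equation}\label{Gf}
\|G_t\langle f\rangle_t\|_2\le C\|f\|_2 .
\end{equation}
Moreover, $\int_{|x-y|\ge\varepsilon}|K_t(x,y)f(y)|dy\le CG_t(x)t^{-n/2}e^{-\kappa\varepsilon/(2t)}\|f\|_2$, and the norm of $G_t$ in $L^{q_0}$ of a unit cube is at most $C(1+t)^{n/q_0}$. Since $q_0>2$, the integrals defining $S_rf(x)$, and the truncations of \eqref{kernel} for $V=0$, converge absolutely for almost every $x$.

We now introduce the correctors. For $k=1,\dots,n$, with $\mathrm e_k$ the coordinate vectors, let
$$
\chi_t^k=J_tx_k-x_k=t^2J_t\dv(A\mathrm e_k),\qquad M_t^k=\mathrm e_k+\nabla\chi_t^k,\qquad\Phi_t^k=(1-t^2\Delta)^{-1}(AM_t^k).
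$$
Let $M_t$ and $\Phi_t$ be the matrices with these columns. Note that $t^2\dv(AM_t^k)=\chi_t^k$. For $t=1$, the functions $\chi$, $M$, $\Phi$, $\nabla\Phi$ have norm at most $C$ in $L^2_\kappa$.

We say that $u_t(x)$ is a \emph{Carleson function} if $\int_0^{\ell(Q)}\int_Q|u_t(x)|^2\,dx\,dt/t\le C|Q|$ for all cubes $Q$. For $\chi_t/t$ the next lemma is the central estimate of \cite{AHLMT}. We also need it for the averaged flux $\Phi_t$.

\begin{Lema}\label{Lcarl}
$\chi_t/t$ and $t\nabla\Phi_t$ are Carleson functions.
\end{Lema}

\begin{proof}
Fix $i,j,k$, let $\epsilon=\sqrt\lambda/\Lambda$, and consider the system
$$
\mathbf L(u,w)=\big(Lu,\,-\Delta w-\epsilon\,\partial_i(A\nabla u)_j\big).
$$
It is elliptic, since $\epsilon\Lambda|\xi||\xi'|\le\frac\lambda2|\xi|^2+\frac12|\xi'|^2$. Its resolvent satisfies
$$
(1+t^2\mathbf L)^{-1}(g,0)-(g,0)=\big(J_tg-g,\ \epsilon t^2\partial_i(1-t^2\Delta)^{-1}(A\nabla J_tg)_j\big).
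$$
For $g=(x-x_Q)_k$ the right side is $(\chi_t^k,\epsilon t^2\partial_i(\Phi_t^k)_j)$. Split this $g$ as $\zeta g+(1-\zeta)g$, where $\zeta$ is a smooth cutoff equal to $1$ on $3Q$ and supported in $4Q$. By \eqref{kato}, the contribution of $\zeta g$ to the Carleson integral is at most $C\|\nabla(\zeta g)\|_2^2\le C|Q|$. By the exponentially weighted bounds for the resolvent, the part coming from $(1-\zeta)g$ has norm at most $Ct^2\ell(Q)^{-1}|Q|^{1/2}$ in $L^2(Q)$ for $t\le\ell(Q)$. Its contribution is therefore also at most $C|Q|$.
\end{proof}

Fix $0\le\eta\in C_c^\infty(Q_0)$ with $\int\eta=1$, and $\Lambda_1=\Lambda_1(n,\lambda,\Lambda)\ge1$ such that $|\int\eta M^*AM|\le\Lambda_1$. Let $\mathcal A$ be the compact set of constant matrices $a$ with $|a|\le\Lambda_1$ and $\operatorname{Re}a\xi\cdot\bar\xi\ge\min\{1,\lambda/4\}|\xi|^2$. For $a\in\mathcal A$ let $L_a=-\dv a\nabla$ and $J_a=(1+L_a)^{-1}$.

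For small $\kappa$, Mikhlin's theorem and conjugation show that $J_a:W^{k,s}_\kappa\to W^{k+2,s}_\kappa$ for $k=0,1$. For $n+1\le i\le m$, the convolution kernel $p_i$ of $J_a^i$ is even, and a shift of the contour in its Fourier integral gives $|p_i(z)|+|\nabla p_i(z)|\le Ce^{-2\kappa|z|}$. All these bounds are uniform in $a$. We denote by $k_t^a$ the convolution kernel of $t\nabla(1+t^2L_a)^{-m}$. It is an \emph{odd} function.

\begin{Lema}\label{Ltwo}
Let $t=1$ and $\Gamma=\|\chi\|_{2,\kappa}+\|\nabla\Phi\|_{2,\kappa}$. There is $a\in\mathcal A$ such that
\begin{align}
\|Jh-J_ah\|_{2,3\kappa}&\le C\Gamma\|h\|_{s,\kappa},\label{two1}\\
\|\nabla Jh-M\nabla J_ah\|_{2,3\kappa}&\le C\Gamma\|h\|_{W^{1,s}_\kappa}.\label{two2}
\end{align}
\end{Lema}

\begin{proof}
We first find $a\in\mathcal A$ with $\|\Phi-a\|_{2,2\kappa}\le C\Gamma$. If $\Gamma$ exceeds a small constant, we take $a=I$. Otherwise we take $a=\int\eta M^*AM$. Integrating by parts, $|\int\eta\nabla\chi|\le C\Gamma$, and so
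$$
\operatorname{Re}a\xi\cdot\bar\xi\ge\lambda\Big|\int\eta M\xi\Big|^2\ge\lambda|\xi|^2/4 .
$$
Thus $a\in\mathcal A$. Since $AM=\Phi-\Delta\Phi$ and $\dv(AM^k)=\chi^k$,
$$
a_{lk}-\int\eta\,\Phi^k_l=\int\nabla\eta\cdot\nabla\Phi^k_l-\int\overline{\chi^l}\,\big(\eta\chi^k+AM^k\cdot\nabla\eta\big)=O(\Gamma).
$$
The Poincar\'e inequality on the balls $B(0,j)$, $j\in\mathbb N$, gives $\|\Phi-\int\eta\Phi\|_{2,2\kappa}\le C\Gamma$. This proves the claim.

Next put
$$
\sigma^k_{ij}=\partial_i\Phi^k_j-\partial_j\Phi^k_i,\qquad b^k=\nabla\dv\Phi^k=\nabla(1-\Delta)^{-1}\chi^k .
$$
With summation over repeated indices, $(AM^k)_i=\Phi_i^k-b_i^k+\partial_j\sigma^k_{ij}$. The function $\mathfrak g=|\chi|+|b|+|\sigma|+|\Phi-a|$ satisfies $\|\mathfrak g\|_{2,2\kappa}\le C\Gamma$.

Let $\phi=J_ah$ and $v=\phi+\chi^k\partial_k\phi$, so that $\nabla v=M\nabla\phi+\chi^k\nabla\partial_k\phi$. Since $\sigma^k$ is skew-symmetric, $\partial_i(\partial_j\sigma^k_{ij}\,\partial_k\phi)=-\partial_i(\sigma^k_{ij}\,\partial_j\partial_k\phi)$. Therefore
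$$
(1+L)v=h+\chi^k\partial_k\phi-\dv H,
$$
where
$$
H_i=((\Phi-a)\nabla\phi)_i-b_i^k\partial_k\phi-\sigma^k_{ij}\partial_j\partial_k\phi+\chi^k(A\nabla\partial_k\phi)_i .
$$
We obtain
\begin{equation}\label{twoid}
Jh=v-J(\chi^k\partial_k\phi-\dv H),\qquad |\chi^k\partial_k\phi|+|H|\le C\mathfrak g\,(|\nabla\phi|+|\nabla^2\phi|).
\end{equation}

Suppose that $h\in L^s_\kappa$. Then $\nabla\phi,\nabla^2\phi\in L^s_\kappa$, and $\nabla\phi\in L^\infty_\kappa$ because $s>n$. Hence $\|v-\phi\|_{2,3\kappa}\le C\Gamma\|h\|_{s,\kappa}$. As $1/q_0'=1/2+1/s$, the same bound holds for $\chi^k\partial_k\phi$ and $H$ in $L^{q_0'}_{3\kappa}$. Now \eqref{two1} follows from \eqref{twoid} and the last map in \eqref{weight}.

If $h\in W^{1,s}_\kappa$, then $\nabla^2\phi\in L^\infty_\kappa$ as well. The functions $\chi^k\partial_k\phi$, $H$ and $\nabla v-M\nabla\phi$ are then bounded in $L^2_{3\kappa}$ by the right side of \eqref{two2}. We conclude by \eqref{twoid} and \eqref{weight} with $p=2$.
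\end{proof}

\begin{Th}\label{Thom}
The function
$$
e_t(x)=\inf_{a\in\mathcal A}\ t^{n/s}\Big(\int\big|K_t(x,y)-M_t(x)k_t^a(x-y)\big|^{s'}e^{s'\kappa|x-y|/(2t)}\,dy\Big)^{1/s'}
$$
is a Carleson function.
\end{Th}

\begin{proof}
Let $t=1$, and take $a$ and $\Gamma$ from Lemma \ref{Ltwo}. We write
$$
\nabla J^m-M\nabla J_a^m=(\nabla J-M\nabla J_a)J_a^{m-1}+\sum_{j=1}^{m-1}\nabla J^j(J-J_a)J_a^{m-1-j}.
$$
We claim that the kernel $E$ of each term on the right satisfies
\begin{equation}\label{Eb}
\int_{Q_0}\|E(x,\cdot)\|^2_{s',-\kappa/2}\,dx\le C\Gamma^2 .
\end{equation}

The first term, and the terms with $j\le n$, have the form $TJ_a^i$ with $i\ge n+1$. By Lemma \ref{Ltwo}, $T$ maps $W^{1,s}_\kappa$ into $L^2(Q_0)$ with norm at most $C\Gamma$. Thus $E(\cdot,y)=T(p_i(\cdot-y))$ has norm at most $C\Gamma e^{-\kappa|y|}$ in $L^2(Q_0)$. Since $s'\le2$, Minkowski's inequality gives \eqref{Eb}.

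If $j\ge n+1$, then \eqref{two1} shows that, for almost every $x\in Q_0$ and all $h\in L^s_\kappa$,
$$
\Big|\int k_j(x,y)\,(J-J_a)J_a^{m-1-j}h(y)\,dy\Big|\le C\Gamma\|k_j(x,\cdot)\|_{2,-3\kappa}\|h\|_{s,\kappa}.
$$
By duality, $\|E(x,\cdot)\|_{s',-\kappa}\le C\Gamma\|k_j(x,\cdot)\|_{2,-3\kappa}$, and \eqref{Eb} follows from Lemma \ref{Lker}.

Hence $[e_1]_{2,Q_0}\le C\Gamma$. After rescaling, for every $z$ and $t$,
$$
[e_t]^2_{2,z+tQ_0}\le Ct^{-n}\int\big(|\chi_t(y)/t|^2+|t\nabla\Phi_t(y)|^2\big)e^{-2\kappa|y-z|/t}dy .
$$
We integrate over $z\in3Q$ and $0<t<\ell(Q)$. The right side is then at most $C$ times a sum of Carleson integrals over translates of $Q$, with exponentially decreasing coefficients. Lemma \ref{Lcarl} finishes the proof.
\end{proof}

\section{Variation operators associated with the gradients of the semigroups}

In this section we prove Theorem \ref{Tsemi} and bound the variation of $S_r$. Both are consequences of the following result.

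\begin{Prop}\label{Plong}
Let $\rho>2$, and suppose that $\varphi(z)-(1+z)^{-2}\in\Psi$. For $f\in L^2$, the sequence $w_r=R\varphi(r^2L)f$, $r\in\D$, satisfies
$$
\|V_\rho(w_r)\|_2+\sup_{\alpha>0}\alpha\|N_\alpha(w_r)^{1/2}\|_2\le C\|f\|_2 .
$$
\end{Prop}

Since $V_\rho\le V_2$ and $\alpha^2N_\alpha\le V_2^2$, \eqref{sq} reduces the proposition to the case $\varphi(z)=(1+z)^{-2}$. By monotone convergence we may restrict $r$ to a finite range, provided that our bounds do not depend on it. All dyadic cubes in this section have sides in that range. We fix $q$ with $2<q<\min\{\rho,q_0\}$, and assume that $f\ne0$.

Let $\psi_0(z)=3z^{1/2}(2+5z)(1+4z)^{-2}$, which belongs to $\Psi$. A direct computation gives
$$
w_t-w_{2t}=t\nabla J_tF_t,\qquad F_t=J_t\psi_0(t^2L)f .
$$
For a dyadic cube $P$ of side $t$ we define
$$
d_P=\one_P(w_t-w_{2t}),\qquad c_P=\langle\psi_0(t^2L)f\rangle_t(x_P).
$$
Then $c_P>0$, because $\psi_0(t^2L)$ is injective, and $\sum_Pc_P^2|P|\le C\|f\|_2^2$ by \eqref{sq}. If $P,P'$ have side $t$ and $\dist(P,P')=kt$, then \eqref{weight} gives
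\begin{equation}\label{off}
[F_t]_{q_0,P'}\le Ce^{\kappa k}c_P,\qquad
[t\nabla J_t(\one_{P'}h)]_{q_0,P}\le Ce^{-\kappa_0k}[h]_{2,P'} .
\end{equation}
In particular, $[d_P]_{q_0,P}\le Cc_P$.

We call a family of dyadic cubes \emph{hereditary} if it contains the dyadic subcubes of each of its members.

\begin{Lema}\label{Ltree}
Let $\mathcal T=\mathcal F_1\setminus\mathcal F_2$, where $\mathcal F_1$ and $\mathcal F_2$ are hereditary, and let $g_{\mathcal T}=(\sum_{P\in\mathcal T}c_P^2\one_P)^{1/2}$. Then
$$
\Big\|\sum_{P\in\mathcal T}d_P\Big\|_q\le C\|g_{\mathcal T}\|_q .
$$
\end{Lema}

\begin{proof}
Let $U_t$ be the union of the cubes of $\mathcal T$ of side $t$. Then
$$
\sum_{P\in\mathcal T}d_P=\sum_tt\nabla J_t(\one_{U_t}F_t)+\sum_t\big(\one_{U_t}t\nabla J_t(\one_{U_t^c}F_t)-\one_{U_t^c}t\nabla J_t(\one_{U_t}F_t)\big)=Y_1+Y_2 .
$$

We have $t\nabla J_t=R\psi(t^2L)$, with $\psi(z)=z^{1/2}(1+z)^{-1}$. By \eqref{syn} and the $L^q$-boundedness of $R$,
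$$
\|Y_1\|_q^2\le C\Big\|\sum_t\one_{U_t}|F_t|^2\Big\|_{q/2}.
$$
If $0\le h\in L^{(q/2)'}$, then H\"older's inequality on each cube and \eqref{off} give
$$
\int\sum_t\one_{U_t}|F_t|^2h\le C\int g_{\mathcal T}^2\,\mathcal M_{(q_0/2)'}h .
$$
As $(q/2)'>(q_0/2)'$, we conclude that $\|Y_1\|_q\le C\|g_{\mathcal T}\|_q$.

To treat $Y_2$, let $k(P)=\dist(P,U_t^c)/t$ for $P\in\mathcal T$ of side $t$. We claim that, for each integer $k\ge1$ and each dyadic cube $Q$,
\begin{equation}\label{pack}
\sum_{P\in\mathcal T,\ P\subset Q,\ k(P)\le k}|P|\le Ck^n|Q| .
\end{equation}
For each $P$ in this sum choose $P'\notin\mathcal T$, of the same size, with $\dist(P,P')\le k\ell(P)$. Observe that, for any dyadic cube $S$, the dyadic cubes $P$ with $\ell(P)\le\ell(S)$ and $\dist(P,\partial S)\le k\ell(P)$ have total measure at most $Ck^n|S|$. With $S=Q$, this accounts for those $P$ for which $P'\not\subset Q$.

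Suppose that $P'\subset Q$. Either $P'\notin\mathcal F_1$ or $P'\in\mathcal F_2$. So there is a maximal cube $S$ of $\mathcal F_1$ or of $\mathcal F_2$ that contains exactly one of $P$ and $P'$. Necessarily $S\subset Q$, $\ell(P)\le\ell(S)$ and $\dist(P,\partial S)\le k\ell(P)$. The maximal cubes of each family are disjoint, and \eqref{pack} follows.

By \eqref{pack}, the numbers $e^{-\kappa k(P)}|P|$, $P\in\mathcal T$, form a Carleson sequence. Only pairs of cubes $P\subset U_t$, $P'\subset U_t^c$ occur in $Y_2$, and their distance is at least $k(P)t$. Hence \eqref{off} and Carleson's lemma give, for $h\in L^{q'}$,
$$
\int|Y_2||h|\le C\sum_{P\in\mathcal T}e^{-\kappa k(P)}|P|\,c_P\inf_P\mathcal M_{q_0'}h\le C\int g_{\mathcal T}\,\mathcal M_{q_0'}h .
$$
Since $q'>q_0'$, this shows that $\|Y_2\|_q\le C\|g_{\mathcal T}\|_q$.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{Plong}]
We use the accumulated square function as a new time. Put
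$$
\sigma_P=\sum_{P'\supseteq P}c_{P'}^2,\qquad I_P=(\sigma_P-c_P^2,\sigma_P],\qquad\sigma(x)=\sum_{P\ni x}c_P^2 .
$$
Then $\int\sigma\le C\|f\|_2^2$, and for each $x$ the intervals $I_P$, $P\ni x$, partition $(0,\sigma(x)]$. Define
$$
X_u(x)=\sum_P\frac{|I_P\cap(0,u]|}{c_P^2}\,d_P(x),\qquad u\ge0 .
$$
The path $u\mapsto X_u(x)$ is continuous, and it is constant for $u\ge\sigma(x)$. Up to an additive constant, it passes in order through the values $w_r(x)$. It is thus enough to estimate $V_q(X)$ and $N_\alpha(X)$.

For $I=(u_1,u_2]$ let $X(I)=X_{u_2}-X_{u_1}$. We claim that
\begin{equation}\label{kolm}
\|X(I)\|_q^q\le C\int|I\cap(0,\sigma(x)]|^{q/2}dx .
\end{equation}
The family $\mathcal T=\{P:I_P\subset I\}$ is the difference of the hereditary families $\{P:\sigma_P-c_P^2\ge u_1\}$ and $\{P:\sigma_P>u_2\}$. Also $g_{\mathcal T}(x)^2\le|I\cap(0,\sigma(x)]|$. So Lemma \ref{Ltree} bounds the contribution of $\mathcal T$. At each $x$ at most two other cubes contribute to $X(I)$, with coefficients $\theta_P=|I_P\cap I|/c_P^2\le1$. For these,
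$$
\|\theta_Pd_P\|_q^q\le C\theta_P^qc_P^q|P|\le C|I_P\cap I|^{q/2}|P| .
$$
Summing over $P$, we obtain \eqref{kolm}.

Let $I$ be a dyadic interval, and let $v_I(x)$ be the $q$-variation of $X_u(x)$ on $\bar I$. Every subinterval with dyadic endpoints is a disjoint union of dyadic intervals, at most two of each length. By continuity and Minkowski's inequality,
$$
v_I\le2\sum_{j\ge0}\Big(\sum_{I'\subset I,\ |I'|=2^{-j}|I|}|X(I')|^q\Big)^{1/q}.
$$
By \eqref{kolm}, the $q$-th power of the $L^q$ norm of the $j$-th term is at most $C(2^{-j}|I|)^{q/2-1}\int|I\cap(0,\sigma(x)]|dx$. Since $q>2$, we can sum in $j$ and get
\begin{equation}\label{vI}
\|v_I\|_q^q\le C|I|^{q/2-1}\int|I\cap(0,\sigma(x)]|\,dx .
\end{equation}

Given $\alpha>0$, choose $h\in\D$ with $h\le\alpha^2<2h$. The jumps can be taken in $[0,\sigma(x)]$. At most $\sigma(x)/h$ of them have a multiple of $h$ in the interior of their time interval. Each of the others takes place in one closed dyadic interval of length $h$. Thus
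$$
N_\alpha(X)\le\sigma/h+\alpha^{-q}\sum_{|I|=h}v_I^q,
$$
and \eqref{vI} gives $\alpha^2\int N_\alpha(X)\le C\int\sigma$. This is the jump inequality.

Finally, let $v_k=v_{(2^k,2^{k+1}]}$, $O_k=\{\sigma>2^k\}$ and $a_k=2^k|O_k|$, for $k\in\mathbb Z$. The function $v_k$ vanishes outside $O_k$, and $\|v_k\|_q\le C2^{k/2}|O_k|^{1/q}$ by \eqref{vI}. For $j\le k$,
$$
\int v_jv_k\le\|v_j\|_q\|v_k\|_q|O_k|^{1-2/q}\le C2^{-(k-j)(1/2-1/q)}a_j^{1/q}a_k^{1/q'} .
$$
Since $V_q(X)\le\sum_kv_k$, it follows that $\|V_q(X)\|_2^2\le C\sum_ka_k\le C\int\sigma\le C\|f\|_2^2$.
\end{proof}

Proposition \ref{Plong} applies to $S_rf$. Indeed, $S_r=R\varphi(r^2L)$ with
$$
\varphi(z)=c_mz^{1/2}\int_1^\infty(1+u^2z)^{-m}du,
$$
and this function is $1+O(|z|^{1/2})$ at the origin and $O(|z|^{-1})$ at infinity.

\begin{proof}[\bf Proof of Theorem \ref{Tsemi}]
Let $f=L^{1/2}g$, and let $\varphi(z)$ be $e^{-z}$ or $e^{-\sqrt z}$. After a change of parameter, our family is $w_t=R\varphi(t^2L)f$. We have
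$$
V_\rho(w_t:t>0)\le CV_\rho(w_r:r\in\D)+C\Big(\int_0^\infty|t\partial_tw_t|^2\frac{dt}t\Big)^{1/2}.
$$
Proposition \ref{Plong} bounds the first term. Since $z\varphi'(z)\in\Psi$, \eqref{sq} bounds the second. Also $\|f\|_2\le C\|\nabla g\|_2$. Where the variation is finite, $w_t(x)$ converges as $t\to0^+$. The limit agrees almost everywhere with the $L^2$ limit, which is $Rf=\nabla g$.
\end{proof}

\section{Variation operators associated with the Riesz transform $R^{\cL}$}

We now prove Proposition \ref{Ppv} and Theorem \ref{Tmain}. We begin with the error made when the truncation in $t$ is replaced by a sharp one.

For $t>0$ and $r\in\D$, let $\mu=\min\{t/r,r/t\}$ and
$$
Z_{t,r}(x)=\begin{cases}\{y:|x-y|\le2r\},&t\ge r,\\ \{y:|x-y|>r\},&t<r.\end{cases}
$$
We define
$$
D_{t,r}f(x)=\sup\Big(\sum_i\Big|\int_{Z_i}K_t(x,y)f(y)\,dy\Big|^2\Big)^{1/2}.
$$
The supremum is over all finite families of disjoint annuli $Z_i=\{y:r_i<|x-y|\le r_i'\}$ contained in $Z_{t,r}(x)$, where $0\le r_i<r_i'\le\infty$. We also put
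$$
Df=\Big(\sum_{r\in\D}\Big(\int_0^\infty D_{t,r}f\,\frac{dt}t\Big)^2\Big)^{1/2}.
$$

\begin{Lema}\label{LD}
The operator $D$ is bounded in $L^2(\R^n)$.
\end{Lema}

\begin{proof}
We first prove three pointwise estimates:
\begin{align}
D_{t,r}f&\le C\mu^{1/2}G_t\langle f\rangle_t,\label{D1}\\
D_{t,r}d&\le C(u/t)^{1/2}G_t\langle d\rangle_t,\label{D2}\\
D_{t,r}1&\le C\mu^{1/s}e_t .\label{D3}
\end{align}
In \eqref{D2}, $d$ is any function with mean zero on every dyadic cube of some side $u\le t$.

Take $t=1$ and $x=0$, and write $K(y)=K_1(0,y)$ and $G=G_1(0)$. The function $\tilde K=e^{\kappa|y|}K$ has $W^{1,2}$ norm at most $CG$. Integrating along rays, we see that $\int_{|y|=b}|\tilde K|^2\le2\int_{|y|>b}|\tilde K||\nabla\tilde K|$ for all $b>0$. Hence
\begin{equation}\label{layer}
\int_{b<|y|<b'}|\tilde K|^2\le C(b'-b)G^2 .
\end{equation}
Estimate \eqref{D1} follows from the Cauchy--Schwarz inequality, using \eqref{layer} if $r\le1$ and the exponential weight if $r>1$.

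For \eqref{D2}, fix an annulus $Z_i$. On each cube of side $u$ contained in $Z_i$ we subtract from $K$ its mean and use the Poincar\'e inequality. The rest of $Z_i$ lies in two spherical layers of width $Cu$, where we use \eqref{layer}. We obtain
$$
\Big|\int_{Z_i}Kd\Big|\le C(u+u^{1/2})G\,\|e^{-\kappa|y|}d\|_{L^2(Z_i)} .
$$
Summing the squares over the disjoint annuli gives \eqref{D2}.

For \eqref{D3}, note that $M_1(0)k_1^a(-y)$ is odd in $y$, so it has integral zero on each $Z_i$. We subtract it from $K$ and apply H\"older's inequality. This gives the bound $e_1(0)\|e^{-\kappa|y|/2}\one_{Z_{1,r}(0)}\|_s$, which is at most $C\mu^{1/s}e_1(0)$.

Now let $E_u$ be the averaging operator over the dyadic cubes of side $u$, and let $d_u=E_{u/2}f-E_uf$. Given $t$, take $\ell\in\D$ with $\ell\le t<2\ell$, and write
$$
f(y)=\sum_{u\le\ell}d_u(y)+\big(E_\ell f(y)-E_\ell f(x)\big)+E_\ell f(x).
$$
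For the terms of the first sum, \eqref{D1}, \eqref{D2} and \eqref{Gf} give $\|D_{t,r}d_u\|_2\le C\mu^{1/4}(u/t)^{1/4}\|d_u\|_2$.

By \eqref{D1}, the second part contributes at most
$$
C\mu^{1/2}G_t(x)\Big(\sum_{k\in\mathbb Z^n}e^{-\kappa|k|/2}|E_\ell f(x+k\ell)-E_\ell f(x)|^2\Big)^{1/2}.
$$
The last factor is constant on dyadic cubes of side $\ell$, so $G_t$ can be dropped when we take the $L^2$ norm. We have $E_\ell f=\sum_{u>\ell}d_u$. Since $d_u$ is constant on dyadic cubes of side $u/2$,
$$
\|d_u(\cdot+k\ell)-d_u\|_2\le C(|k|\ell/u)^{1/2}\|d_u\|_2 .
$$

For the third part we use \eqref{D3}. Altogether, $\|D_{t,r}f\|_2\le C\mu^\theta\Theta(t)$, where $\theta=\min\{1/4,1/s\}$ and
$$
\Theta(t)=\sum_{u\in\D}\min\{u/t,t/u\}^{1/4}\|d_u\|_2+\|e_tE_\ell f\|_2 .
$$
By the orthogonality of the $d_u$, Theorem \ref{Thom} and the Carleson embedding theorem, $\int_0^\infty\Theta(t)^2dt/t\le C\|f\|_2^2$. Minkowski's inequality and Schur's test complete the proof.
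\end{proof}

We turn to the potential. If $V\ne0$, its critical radius is
$$
\gamma(x)=\sup\Big\{r>0:r^{2-n}\int_{B(x,r)}V\le1\Big\}.
$$
By Gehring's lemma and \cite[Section 1]{Sh}, there are $0<\delta<1<N$ such that
\begin{gather}
r^{2-n}\int_{B(x,r)}V\le C\max\{(r/\gamma(x))^\delta,(r/\gamma(x))^N\},\label{V1}\\
c\Big(1+\frac{|x-y|}{\gamma(x)}\Big)^{-N}\le\frac{\gamma(y)}{\gamma(x)}\le C\Big(1+\frac{|x-y|}{\gamma(x)}\Big)^{1-\delta},\label{V2}\\
\int|u|^2\gamma^{-2}\le C\int\big(|\nabla u|^2+V|u|^2\big).\label{V3}
\end{gather}
Let $\tau(x)\in\D$ satisfy $\tau(x)\le\gamma(x)<2\tau(x)$. If $V=0$, we put $\tau=\infty$ and $S_\infty=0$. By Lemma \ref{Lker}, $\cK_t$ has a locally square integrable kernel. We define
$$
\mathcal E_t(x,y)=\cK_t(x,y)-\one_{\{t<\tau(x)\}}K_t(x,y),\qquad
\mathcal Ef(x)=\int_0^\infty\!\!\int|\mathcal E_t(x,y)f(y)|\,dy\,\frac{dt}t .
$$

\begin{Lema}\label{LE}
The operator $\mathcal E$ is bounded in $L^2(\R^n)$.
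\end{Lema}

\begin{proof}
We may assume that $V\ne0$. Let $\omega(x,t)=\min\{t/\gamma(x),\gamma(x)/t\}$. By \eqref{V2},
\begin{equation}\label{omega}
\omega(x,t)\le C(1+|x-y|/t)^N\omega(y,t)^\delta .
\end{equation}

Take $t=1$, and let $\gamma_0=\gamma(0)$ and $-\kappa_0\le\beta<\beta'\le\kappa_0$. Suppose first that $\gamma_0\ge1$. By \eqref{V1} and the reverse H\"older inequality, the $L^{n/2}$ norm of $V$ on a unit cube centered at $z$ is at most $C\gamma_0^{-\delta}(1+|z|)^{N+n}$. The Sobolev inequality on unit cubes then gives
\begin{equation}\label{loc}
\|V\|_{W^{1,2}_\beta\to W^{-1,2}_{\beta'}}\le C\gamma_0^{-\delta}\qquad(\gamma_0\ge1).
\end{equation}
If $\gamma_0\le1$, then $\gamma(y)\le C\gamma_0^\delta(1+|y|)$ by \eqref{V2}. Applying \eqref{V3} to $e^{-\beta|y|}\cJ h$, we get
\begin{equation}\label{glob}
\|\cJ\|_{L^2_\beta\to L^2_{\beta'}}\le C\gamma_0^{\delta}\qquad(\gamma_0\le1).
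\end{equation}

We claim that $\mathcal E_1$ has Hilbert--Schmidt norm at most $C\omega(0,1)^\delta$ from $L^2_\kappa$ to $L^2(Q_0)$. If $\gamma_0$ is large, then $\tau>1$ on $Q_0$, and there
$$
\mathcal E_1=\nabla(\cJ^m-J^m)=-\sum_{j=1}^m\nabla J^jV\cJ^{m+1-j}.
$$
In each term we use \eqref{loc} for $V$ and Lemma \ref{Lker}(i) for $n$ of the resolvents, increasing the weight parameter slightly at each step. If $\gamma_0$ is small, then $\tau\le1$ on $Q_0$ and $\mathcal E_1=\nabla\cJ^m$ there. We use \eqref{glob} for one factor and Lemma \ref{Lker}(i) for $n$ others. In the remaining case $\gamma_0\sim1$, both $\cK_1$ and $K_1$ have Hilbert--Schmidt norm at most $C$. This proves the claim.

After rescaling, for each cube $Q$ of side $t$,
$$
\Big\|\int|\mathcal E_t(\cdot,y)f(y)|dy\Big\|_{L^2(Q)}\le C\omega(x_Q,t)^\delta\Big(\int|f(y)|^2e^{-\kappa|y-x_Q|/t}dy\Big)^{1/2}.
$$
We sum over a tiling by such cubes. The Cauchy--Schwarz inequality and \eqref{omega} yield
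$$
\iint|h(x)\mathcal E_t(x,y)f(y)|\,dy\,dx\le C\|\omega(\cdot,t)^{\delta^2/2}h\|_2\,\|\omega(\cdot,t)^{\delta^2/2}f\|_2 .
$$
Since $\int_0^\infty\omega(x,t)^{\delta^2}dt/t\le C$ for all $x$, the lemma follows by integration in $t$.
\end{proof}

\begin{proof}[\bf Proofs of Proposition \ref{Ppv} and Theorem \ref{Tmain}]
Let $f\in L^2$. The truncations of the kernel \eqref{kernel} converge absolutely for almost every $x$, by Lemma \ref{LE} and the observation following \eqref{Gf}.

Fix such an $x$, and write $\tau=\tau(x)$. For $\varepsilon\in[r,2r)$, $r\in\D$, put $\bar r=\min\{r,\tau\}$. Then
\begin{equation}\label{dec}
R^{\cL,\varepsilon}f(x)=\big(S_{\bar r}f(x)-S_\tau f(x)\big)+Y(\varepsilon)+c_m\int_0^\infty\!\!\int_{|x-y|>\varepsilon}\mathcal E_t(x,y)f(y)\,dy\,\frac{dt}t,
\end{equation}
where
$$
Y(\varepsilon)=c_m\int_0^{\bar r}\!\!\int_{|x-y|>\varepsilon}K_t(x,y)f(y)\,dy\,\frac{dt}t-c_m\int_{\bar r}^{\tau}\!\!\int_{|x-y|\le\varepsilon}K_t(x,y)f(y)\,dy\,\frac{dt}t .
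$$
The $\rho$-variation and the jump function of the first term of \eqref{dec} are at most those of the sequence $S_rf(x)$. The $1$-variation of the last term is at most $c_m\mathcal Ef(x)$. On each interval $[r,2r)$, both the supremum of $|Y|$ and the $2$-variation of $Y$ are at most $c_m\int_0^\infty D_{t,r}f(x)\,dt/t$. Hence $V_2(Y)\le CDf(x)$, and $Y(\varepsilon)\to0$ as $\varepsilon\to0^+$ if $Df(x)<\infty$. In particular,
\begin{equation}\label{master}
V_\rho(R^{\cL,\varepsilon}f)\le C\big(V_\rho(S_rf)+Df+\mathcal Ef\big).
\end{equation}
In the same way,
$$
\alpha N_\alpha(R^{\cL,\varepsilon}f)^{1/2}\le C\big(\alpha N_{\alpha/2}(S_rf)^{1/2}+Df+\mathcal Ef\big).
$$
Proposition \ref{Plong} and Lemmas \ref{LD} and \ref{LE} now give the inequality of Theorem \ref{Tmain}. The maximal operator is dominated by the variation, because $R^{\cL,\varepsilon}f(x)\to0$ as $\varepsilon\to\infty$.

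It follows that $Tf=\lim_{\varepsilon\to0^+}R^{\cL,\varepsilon}f$ exists almost everywhere and that $T$ is bounded in $L^2$. It remains to identify $T$. For $r<r'$ in $\D$, let $g_{r,r'}=c_m\int_r^{r'}\cJ_t^mf\,dt$. Then
$$
|\nabla g_{r,r'}|\le V_\rho(S_rf)+c_m\mathcal Ef\in L^2 .
$$
By \eqref{dec}, and since $Y(\varepsilon)\to0$, we have $\nabla g_{r,r'}\to Tf$ almost everywhere as $r\to0$ and $r'\to\infty$. So this convergence also holds in $L^2$. If $f=\cL^{1/2}g$, then $g_{r,r'}\to g$ in $L^2$ by the functional calculus, and therefore $Tf=\nabla g$. Such functions $f$ are dense in $L^2$, because $\cL$ is sectorial and injective. Thus $T$ is the bounded extension of $\nabla\cL^{-1/2}$.
\end{proof}

\section{Variation operators for real coefficients}

Here $A$ is real, and we prove Theorem \ref{Treal}. By the theorems of Aronson and Nash (see \cite{AT}), the kernel of $e^{-tL}$ is nonnegative, has integral one in each variable, and satisfies Gaussian upper and H\"older bounds. Integrating in time, we see that the kernel of $J^n$ and its H\"older quotients of some order $\theta\in(0,1)$ are $O(e^{-c|x-y|})$. For $n\ge3$ and $1\le i\le n$ we also have
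\begin{equation}\label{green}
0\le\cJ^i(x,y)\le J^i(x,y)\le C|x-y|^{2-n}e^{-c|x-y|}.
\end{equation}

Write $K_1=\nabla J^{n+2}\circ J^n$ and apply Lemma \ref{Lker}(ii) to the first factor. Decreasing $\kappa$ if necessary, we find functions $\tilde G_t$, with $[\tilde G_t]_{2,Q}\le C$ for $\ell(Q)\sim t$, such that
\begin{equation}\label{ptw}
|K_t(x,y)|+\Big(\frac t{|y-y'|}\Big)^\theta|K_t(x,y)-K_t(x,y')|\le\tilde G_t(x)t^{-n}e^{-\kappa|x-y|/t}
\end{equation}
whenever $|y-y'|\le\sqrt n\,t$.

\begin{Lema}\label{LE1}
The operator $\mathcal E$ is bounded in $L^1(\R^n)$.
\end{Lema}

\begin{proof}
We may assume that $V\ne0$. It suffices to show that $\int|\mathcal E_t(x,y)|dx\le C\omega(y,t)^{\delta/2}$. Take $t=1$ and $y=0$, and let $\gamma_0=\gamma(0)$. The functions $h=\cJ^n(\cdot,0)$ and $h_0=J^n(\cdot,0)$ satisfy $0\le h\le h_0\le Ce^{-c|x|}$. We have $\cK_1(\cdot,0)=\nabla\cJ^{n+2}h$ and $K_1(\cdot,0)=\nabla J^{n+2}h_0$. We estimate these functions in $L^2_{-\kappa}$, which is contained in $L^1$.

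If $\gamma_0\le1$, then $\|\cK_1(\cdot,0)\|_{2,-\kappa}\le C\gamma_0^\delta$ by \eqref{glob}. By \eqref{V2}, the set $\{\tau>1\}$ lies in $\{1+|x|\ge c\gamma_0^{-\delta}\}$. Since $\|K_1(\cdot,0)\|_{2,-\kappa}\le C$, the integral of $|K_1(\cdot,0)|$ over that set is at most $C\gamma_0^\delta$.

If $\gamma_0\ge1$, then $\{\tau\le1\}$ lies in $\{1+|x|\ge c\gamma_0\}$, and the integral of $|K_1(\cdot,0)|$ over this set is at most $C\gamma_0^{-\delta}$. It remains to estimate
$$
\cK_1(\cdot,0)-K_1(\cdot,0)=\nabla(\cJ^{n+2}-J^{n+2})h-\nabla J^{n+2}(h_0-h).
$$
The first term has norm at most $C\gamma_0^{-\delta}$, by \eqref{loc} and the resolvent identity. For the second, $J^n-\cJ^n=\sum_{i=1}^nJ^{n+1-i}V\cJ^i$, and $J$ preserves integrals. So \eqref{green} and \eqref{V1} give
$$
\int(h_0-h)\le C\int V(x)|x|^{2-n}e^{-c|x|}dx\le C\gamma_0^{-\delta}.
$$
Together with $0\le h_0-h\le Ce^{-c|x|}$, this shows that $\|h_0-h\|_{2,-\kappa}\le C\gamma_0^{-\delta/2}$. We finish by \eqref{weight}.
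\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{Treal}]
By \eqref{ptw} and Lemma \ref{LE1}, the truncations converge absolutely almost everywhere also for $f\in L^1$, and \eqref{master} holds in $L^1+L^2$. In view of Lemma \ref{LE1}, it is enough to prove that $f\mapsto V_\rho(S_rf)+Df$ is of weak type $(1,1)$. The $L^p$ bounds then follow by interpolation with Theorem \ref{Tmain}. The principal value exists wherever the variation is finite.

Let $f=g+\sum_Pb_P$ be the dyadic Calder\'on--Zygmund decomposition at height $\alpha$. Thus $b_P$ is supported in $P$, has mean zero, and satisfies $\|b_P\|_1\le C\alpha|P|$. The set $\Omega=\bigcup_P3P$ has measure at most $C\|f\|_1/\alpha$, and $g$ is handled by the $L^2$ estimates. Put $b=\sum_Pb_P$ and $b_u=\sum_{\ell(P)=u}b_P$. We estimate the contribution of $b$ outside $\Omega$.

By \eqref{ptw}, for $\ell(P)=u$,
$$
\int_{(3P)^c}|K_tb_P|\,dx\le C\min\{(u/t)^\theta,e^{-cu/t}\}\|b_P\|_1 .
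$$
Since $V_\rho(S_rb)\le c_m\int_0^\infty|K_tb|\,dt/t$, we get $\int_{\Omega^c}V_\rho(S_rb)\le C\|f\|_1$.

For $Db$ we split $D_{t,r}b\le\sum_{u>t}D_{t,r}b_u+\sum_{u\le t}D_{t,r}b_u$.

Suppose that $u>t$ and $x\notin\Omega$. A point $y$ in the support of $b_u$ satisfies $|x-y|\ge u>t$, so it belongs to $Z_{t,r}(x)$ for at most $C|x-y|/t$ values of $r$. Hence, by \eqref{ptw},
$$
\int_{\Omega^c}\sum_{r\in\D}D_{t,r}b_u\,dx\le Ce^{-cu/t}\|b_u\|_1 .
$$
These terms therefore contribute to $Db$ a function whose norm in $L^1(\Omega^c)$ is at most $C\|f\|_1$.

Suppose now that $u\le t$ and $x\notin\Omega$. For every annulus $Z\subset Z_{t,r}(x)$ centered at $x$,
\begin{equation}\label{ann}
\Big|\int_ZK_t(x,y)b_u(y)\,dy\Big|\le C\alpha\,\tilde G_t(x)\min\{(u/t)^\theta,\mu\}.
\end{equation}
To get the first bound, we use cancellation and the H\"older estimate in \eqref{ptw} on the cubes contained in $Z$. The cubes that meet $\partial Z$ lie in two layers of width $Cu$, and they contribute at most $C\alpha\tilde G_t(x)u/t$. The second bound follows from the exponential decay if $t<r$. If $t\ge r$, any cube $P$ that meets $Z_{t,r}(x)$ has side at most $2r$, because $x\notin\Omega$. Thus $\int_Z|b_u|\le C\alpha r^n$, and the second bound holds again.

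We bound one factor in each square of the sum defining $D_{t,r}b_u$ by \eqref{ann}, and the other by the size estimate in \eqref{ptw}. This gives
$$
D_{t,r}b_u(x)^2\le C\alpha\,(u/t)^{\theta/2}\mu^{1/2}\,\tilde G_t(x)^2\,t^{-n}\int|b_u(y)|e^{-\kappa|x-y|/t}dy .
$$
Therefore $\|D_{t,r}b_u\|^2_{L^2(\Omega^c)}\le C\alpha(u/t)^{\theta/2}\mu^{1/2}\|b_u\|_1$. By Minkowski's inequality and Schur's test, the terms with $u\le t$ contribute to $Db$ a function whose squared norm in $L^2(\Omega^c)$ is at most $C\alpha\sum_u\|b_u\|_1\le C\alpha\|f\|_1$. Chebyshev's inequality completes the proof.
\end{proof}

\begin{Rm}
The range $p\le2$ in Theorem \ref{Treal} cannot be enlarged for the whole class of real coefficients. For each $p>2$, an example of Kenig gives a real symmetric $A$ in $\R^2$ for which $R$ itself is unbounded in $L^p$; see \cite{AT}.
\end{Rm}

\begin{Rm}
For complex $A$ we have treated only $p=2$. We leave open whether the variation of the sharp truncations is bounded in the whole range of exponents in which $R^{\cL}$ is bounded. We also leave open the case of the commutators studied in \cite{BFHR}.
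\end{Rm}

\end{document}
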